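# Aperiodicity and Undecidability in the Packing of Convex Solids

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct convex solids, arbitrarily close to the ball, none of whose densest packings of three-space is periodic. We also prove that no algorithm decides whether a convex polytope in three-space has a given packing density. The proofs rest on a localized form of the Kepler conjecture.

## 1. Overview

This section states the results and reduces them to a single construction.

Let $B$ be the unit ball in $\mathbb R^3$ and let $\mathrm{Rh}$ be a rhombic dodecahedron circumscribed about it. The Kepler conjecture, proved by Hales with Ferguson [12], solves the packing problem for every convex body $M$ with $B\subset M\subset \mathrm{Rh}$: the face-centered cubic lattice is optimal. We show that an arbitrarily small change of shape can destroy every crystalline solution. Fix such a body $M$, for instance the ball, and a neighborhood $\mathcal N$ of it in the Hausdorff metric.

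**Theorem 1.1.** *There is a convex polytope $K\in\mathcal N$ such that no densest packing of $\mathbb R^3$ by congruent copies of $K$ is invariant under a nonzero translation.*

**Theorem 1.2.** *No algorithm decides, given a convex polytope in $\mathbb R^3$ with rational vertices and a rational number, whether that number is the packing density of the polytope. This remains true for polytopes similar to members of $\mathcal N$.*

A *packing* by $K$ is a family of congruent copies of $K$, mirror images allowed, with disjoint interiors. Its *density* is the upper limit, as $r\to\infty$, of the fraction of the ball $B(0,r)$ that it covers. The *packing density* $\delta(K)$ is the supremum of these densities, and a packing that attains it is *densest*.

A set of *Wang cubes* is a finite set of cubes with colored faces. A *tiling* assigns a cube to each point of $\mathbb Z^3$ so that adjacent faces have equal colors.

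**Theorem 1.3.** *There is an algorithm that turns a set $\mathcal W$ of Wang cubes into a convex polytope $K\in\mathcal N$, with $K/\sqrt2$ rational, such that the following hold.*

1. *$\delta(K)\le \operatorname{vol}(K)/\sqrt{32}$.*
2. *Equality holds if and only if $\mathcal W$ has a tiling.*
3. *If equality holds and some densest packing is invariant under a nonzero translation, then $\mathcal W$ has a tiling with a nonzero period.*

*Proof of Theorems 1.1 and 1.2.* Berger [1] proved that it is undecidable whether a set of Wang squares tiles the plane. He also found a set that tiles the plane, but only without nonzero periods.

Turn each square into a cube by coloring its top and bottom with its own name. Tilings of space are then planar tilings extended constantly along an axis. The number $\operatorname{vol}(K)/\sqrt{32}=\operatorname{vol}(K/\sqrt2)/2$ is rational, so Theorem 1.2 follows.

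For Theorem 1.1, superimpose two such extensions of the aperiodic set, along different axes. The resulting cubes tile, and no tiling has a nonzero period. ∎

**Remark 1.4.** The optimal packings that we construct use only rotations, so the theorems also hold when mirror images are forbidden. Taking $M=\mathrm{Rh}$ gives examples with density arbitrarily close to $1$. Our bodies are not centrally symmetric, and we prove nothing about packings by translates.

### 1.1. Outline of proofs

The body $K$ has many groups of twelve small facets. Each group lets $K$ occupy a site of the face-centered cubic lattice in one orientation, and the orientations play the role of tiles. The facets are slightly tilted, so that two neighbors lie flush only when their tiles match.

The work lies in the upper bound. The body $K$ need not contain the unit ball, so the Kepler bound misses the truth by an amount proportional to the number of bodies. An error of that size, however small the constant, would allow a periodic packing with sparse mistakes to win. We remove the error in two steps.

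First, we prove a Kepler inequality that is exact to first order in the distances between neighbors and charges a fixed price for every defect. Second, we choose the tilts to be sums of equilibrium force systems, each supported on one octahedron. Their first-order effects then cancel exactly wherever the tiles match.

### 1.2. Organization of the Paper

Section 2 constructs $K$. Section 3 proves the localized Kepler inequality. Sections 4 and 5 treat the tilts, and Section 6 completes the proof. The appendix states the results of Hales that we use. Those results are computer-assisted, and we need no further computation.

Hilbert's eighteenth problem asks how equal solids of a given form can be packed most densely. Whether the optimum can always be attained periodically is a well-known problem [7]. The affirmative statement for convex bodies is usually attributed to Zassenhaus. The survey [2] describes the few convex solids whose packing density is known.

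The closest earlier example is the Schmitt–Conway–Danzer biprism [4, 7]. This convex tile forces nonperiodicity only when mirror images are forbidden. Schmitt [17] constructed nonconvex disks with no periodic densest packing. Recent work gives aperiodic single tiles [10, 18] and an undecidability theorem for a single tile [5], all nonconvex, as well as undecidability for sets of several convex tiles [19]. A single convex body has no bumps or notches to enforce matching rules, and here the density has to enforce them.

We use several ideas from elsewhere. Encoding Wang tiles in ground states goes back to Radin [16]. Separating the cost of defects from an elastic estimate follows Flatley and Theil [9]. Kallus [14] studied packings of perturbed balls by linearizing at the face-centered cubic lattice. Equilibrium stresses are a standard tool in the rigidity theory of packings [3].

## 2. From Cubes to Bodies

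### 2.1. Basic Definitions

Let $S$ be the set of twelve unit vectors $(\pm e_i\pm e_j)/\sqrt2$, $i\ne j$. Let $\Lambda$ be the lattice generated by $2S$. It has covolume $\sqrt{32}$ and covering radius $\sqrt2$. We take $\mathrm{Rh}=\{z: p\cdot z\le1 \text{ for } p\in S\}$. Let $G$ be the group of the 48 orthogonal symmetries of $\Lambda$.

Choose a small rational $\varepsilon>0$ and a polytope $B'$, with $B'/\sqrt2$ rational, such that
$$(1+\varepsilon)B\subset B'\subset\operatorname{int}(\sqrt2B),\qquad K_0:=B'\cap \mathrm{Rh}\in\operatorname{int}\mathcal N .$$
An approximation of $(1+2\varepsilon)M\cap(\sqrt2-\varepsilon)B$ will do. The radial function of $K_0$ is at least $1$, with equality exactly on $S$.

The letters $c,C$, with or without subscripts, denote positive constants that are independent of $\mathcal W$. The *center* of a copy of a body is the image of the origin. Centers are also called *vertices*.

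### 2.2. Tiles

Call a point of $\mathbb Z^3$ a *site* if its coordinate sum is even, and a *hole* otherwise. Thus $\Lambda$ is $\sqrt2$ times the set of sites. A site $z$ has six adjacent holes $z+f$, where $f\in\{\pm e_1,\pm e_2,\pm e_3\}$. Identify the set of holes with $\mathbb Z^3$ by means of the basis
$$a_1=e_2+e_3,\qquad a_2=e_1+e_3,\qquad a_3=e_1+e_2 .$$

A *label* is a pair consisting of a cube of $\mathcal W$ and a class of holes modulo $4\mathbb Z^3$. A *tile* $t$ assigns a label $t(f)$ to each of the six vectors $f$, subject to two conditions.

1. The class in $t(f)$ is $\pi+f$, for a class of sites $\pi$ called the *class* of $t$.
2. The cubes in $t(f)$ and $t(f')$ match in the $k$th direction whenever $f'-f=a_k$.

A labeling of the holes is *legal* if every site sees a tile. Two holes that differ by $a_k$ are adjacent to a common site. Hence a legal labeling gives a tiling by $\mathcal W$. Conversely, a tiling gives a legal labeling when each hole is marked with its own class. We may assume that some tile exists, by adding to $\mathcal W$ cubes that occur in no tiling.

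Put $\mu(i,j)=1$ if $j\equiv i+1\pmod 3$, and $\mu(i,j)=-1$ if $j\equiv i-1$. Choose a vector $v_\alpha\in\sqrt2\,\mathbb Q^3$ of length at most $1/2$ for each label $\alpha$. For $p=(f+f')/\sqrt2$ with $f=\pm e_i$ and $f'=\pm e_j$, define
$$g_t(p)=\mu(i,j)\,\bigl(v_{t(f)}-v_{t(f')}\bigr). \tag{1}$$
Write $g_t(p)^\perp$ for its component orthogonal to $p$. The classes of the two labels determine the line through $p$, so $|g_t(p)^\perp|$ depends only on the unordered pair $\{t(f),t(f')\}$.

Also choose a rational rotation $\rho_t$ for each tile. We require it to lie in a small neighborhood of the identity, which depends only on $B'$ and $\mathcal N$. Generic choices have the following properties.

- **(G1)** Each $g_t(p)^\perp$ has nonzero components along both $f-f'$ and $f\times f'$.
- **(G2)** Different pairs of labels give different values of $|g_t(p)^\perp|$.
- **(G3)** If $t\neq t'$, no point of $\rho_tS$ is at distance $0$ or $1$ from a point of $\rho_{t'}S$.

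Such choices can be found by search. Put $\Sigma=\bigcup_t\rho_tS$. Compute a positive rational $\Delta\le\varepsilon$ that is smaller than all of the following:

- the distances between distinct points of $\Sigma$;
- the numbers $\bigl||u-u'|-1\bigr|$, for $u\in\rho_tS$, $u'\in\rho_{t'}S$, $t\ne t'$;
- the nonzero numbers $|g_t(p)^\perp+O\,g_{t'}(p')^\perp|$, for $O\in G$.

### 2.3. The Body

Let $b=c_0\Delta^2$, where $c_0$ is a small rational constant. Define
$$P_t=\{z:(p+b\,g_t(p))\cdot(z-p)\le0\ \text{ for } p\in S\},\qquad K=B'\cap\bigcap_t\rho_tP_t .$$
Then $K/\sqrt2$ is rational. If $c_0$ is small and the rotations are close to the identity, then $K\in\mathcal N$ and $K\supset(1-\beta)K_0$, where $\beta>0$ is as small as we please. Let $r_K$ be the radial function of $K$.

**Lemma 2.1.** *For every unit vector $u$,*
$$r_K(u)\ge1+\min\{\varepsilon,\tfrac12\operatorname{dist}(u,\Sigma)^2\}-3b. \tag{2}$$
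*If $|u-\rho_tp|\le\Delta/4$, then $r_K(u)u$ lies in the facet plane of $\rho_tP_t$ indexed by $p$.*

*Proof.* Consider the plane through a unit vector $p$ with normal $p+bg$, where $|g|\le1$. Let $|u-p|=s$. The ray through $u$ meets the plane, if at all, at distance
$$\frac{1+b\,g\cdot p}{1-s^2/2+b\,g\cdot u}.$$
This is at least $1+s^2/2-3b$, which proves (2). For $s\le\Delta/4$ it is at most $1+\Delta^2/16+3b$. In that case every other point of $\Sigma$ is at distance at least $3\Delta/4$ from $u$, so the other planes and the boundary of $B'$ are met later. ∎

**Lemma 2.2.** *If $\mathcal W$ has a tiling, then $K$ has a packing of density $\operatorname{vol}(K)/\sqrt{32}$.*

*Proof.* Take a legal labeling. If the site $z$ sees the tile $t$, place $\rho_t^{-1}K\subset P_t$ at $\sqrt2z$.

Let $t'$ be the tile at $z+f+f'$. Then $t'(-f')=t(f)$ and $t'(-f)=t(f')$, so (1) gives $g_{t'}(-p)=-g_t(p)$. The two copies therefore lie on opposite sides of a common facet plane. Any other two centers are at least $2\sqrt2$ apart, and $K\subset\sqrt2B$. ∎

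## 3. The Cost of a Defect

This section concerns only $K_0$. It uses the facts (A1)–(A4), the function $L$ and the energy $\mathcal E$ from the appendix.

For a periodic set $X$, all sums and cardinalities refer to one period, which we take to be large. Put
$$\Phi(X)=(\text{volume of a period})-\sqrt{32}\,|X| .$$

A vertex $x$ is *$\eta$-regular* if there is a congruent copy of $\Lambda$ through $x$ such that, within distance $20$ of $x$, each point of either set is within $\eta$ of a point of the other. For small $\eta$, the pairs near $x$ that correspond to neighbors in $\Lambda$ are called *bonds*. They are the edges of a decomposition of the space near $x$ into nearly regular tetrahedra and octahedra. Each bond lies on two of each. For a bond $xy$, put $d=|x-y|-2$.

**Proposition 3.1.** *There are constants $c,C,\beta_0>0$ and a small $\eta>0$ with the following property. Let $X$ be the set of centers of a periodic packing by $(1-\beta)K_0$, where $0\le\beta\le\beta_0$. Then $X$ has a periodic subset $X_0$ of $2\eta$-regular vertices such that*
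$$\Phi(X)\ \ge\sum_{\text{bonds in }X_0}(\sqrt2\,d-Cd^2)+c\,|X\setminus X_0| , \tag{3}$$
*and $C|d|\le0.4$ for each bond in the sum.*

The first step is to exclude defects that cost nothing, such as a wall between two crystals. A density bound alone cannot detect them.

**Lemma 3.2.** *Let $Y$ be the set of centers of a packing by $K_0$. Suppose that*
$$\sum_{w\in Y\setminus\{v\}}L(|v-w|)=12\quad\text{for all }v\in Y,\qquad |Y\cap B(0,r)|\ge\frac{\operatorname{vol}B(0,r)}{\sqrt{32}}-O(r^2).$$
*Then $Y$ is congruent to $\Lambda$.*

*Proof.* A *contact* of $v$ is a vertex at distance $2$ from $v$. By the shape of $K_0$, the directions of the contacts of $v$ lie in a congruent copy of $S$. Call $v$ *full* if it has twelve contacts. They then form a cuboctahedron, and no other vertex is at distance less than $2\sqrt2$ from $v$.

*Almost all vertices are full.* Extend $Y$ to a saturated packing of unit balls. By the Kepler bound, this adds only $O(r^2)$ points to $B(0,r)$. By (A1), all but $O(r^2)$ of the vertices of $Y$ in that ball have twelve neighbors in $Y$ close to a face-centered cubic or hexagonal-close kissing arrangement. Every direction is within $45^\circ$ of a point of either arrangement, so there is no room for a thirteenth point within distance $2.52$. The hypothesis on $L$ then makes all twelve neighbors contacts.

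Choose a vertex $x$ very far from all vertices that are not full. Let $\Lambda_0$ be the copy of $\Lambda$ that contains $x$ and its contacts. Call a point of $\Lambda_0$ *settled* if it is a full vertex whose contacts lie in $\Lambda_0$. A full contact of a settled point is settled, because a triangular face determines the cuboctahedron about a given center. If all points of $\Lambda_0$ are settled, then $Y=\Lambda_0$.

Otherwise, let $v$ be an unsettled point of $\Lambda_0$ nearest to $x$. It has a lattice neighbor nearer to $x$, so $v\in Y$ and $v$ is not full. In particular, $|v-x|$ is large. Put $n=(v-x)/|v-x|$ and
$$N=\{w\in Y:2<|w-v|<2.52\}.$$
The set $N$ is nonempty, by the hypothesis on $L$.

*Every $w\in N$ satisfies $(w-v)\cdot n>0$.* For any point $w$ and unit vector $n$, the open half-ball
$$\{z:|z-w|<2\sqrt2,\ (z-w)\cdot n<0\}$$
meets $\Lambda_0$. Indeed, it contains all but two points of the closed ball $B(w-\sqrt2n,\sqrt2)$. That ball has either a lattice point in its interior or six on its boundary. By compactness, the half-ball contains a lattice point $z$ with $(z-w)\cdot n<-\xi$, for an absolute constant $\xi>0$.

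Now suppose that $w\in N$ and $(w-v)\cdot n\le0$. Then $(z-v)\cdot n<-\xi$ and $|z-v|<6$. Since $|v-x|$ is large, $|z-x|<|v-x|$, so $z$ is settled. As $|w-z|<2\sqrt2$, this forces $w\in\Lambda_0$. But $|w-v|$ is not a distance in $\Lambda_0$.

*No $w\in N$ is a contact of a contact $u$ of $v$.* Otherwise the angle at $u$ between $v$ and $w$ would lie strictly between $60^\circ$ and $90^\circ$. No such angle occurs in $S$.

Translate $N$ slightly in the direction $-n$, keeping the contacts of $v$ fixed. By the last two claims, the result is still a packing of unit balls around $v$, and the sum of the values of $L$ has increased beyond $12$. This contradicts (A2). ∎

For a packing by $K_0$ with center set $Y$, choose a saturated packing of unit balls $V\supset Y$. Put $\mathcal E'(v)=\mathcal E(v)$ for $v\in Y$, and $\mathcal E'(v)=\mathcal E(v)+\sqrt{32}$ for $v\in V\setminus Y$. Call $v$ *irregular* unless it is $\eta$-regular in $V$ and all vertices within distance $21$ of it belong to $Y$.

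**Lemma 3.3.** *For each $\eta>0$ there are $D,\zeta>0$ such that every irregular vertex $v$ satisfies*
$$\sum_{w\in V\cap B(v,D)}\mathcal E'(w)\ge\zeta .$$

*Proof.* Otherwise take counterexamples with $v=0$, $D\to\infty$ and $\zeta\to0$. The added points leave every bounded set. A subsequence of the packings by $K_0$ converges locally. By (A2), the definition of $\mathcal E$ and (13), the limit satisfies the hypotheses of Lemma 3.2. It is therefore congruent to $\Lambda$, which contradicts irregularity. ∎

*Proof of Proposition 3.1.* The set $Y=X/(1-\beta)$ is the center set of a packing by $K_0$. Choose $V$ periodic, and let $I$ be its set of irregular vertices.

Let $\mathcal P$ consist of the tetrahedra and octahedra whose vertices are all at distance more than $D+C_1$ from $I$. Here $C_1$ is a large absolute constant. Let $X_0$ correspond to the vertices at distance more than $D+C_1+3$ from $I$. Since $V$ is saturated, both $|X\setminus X_0|$ and the volume outside $\bigcup\mathcal P$ are $O_\eta(|I|)$.

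*Each $P\in\mathcal P$ is a union of cells.* A nearly regular tetrahedron has circumradius less than $\sqrt2$, so it is a $4$-cell. Each face of an octahedron is a face of such a tetrahedron. Hence no convex cell crosses the boundary of the octahedron, and almost no radius of a $1$-cell crosses it.

Cut the $0$-cells and $1$-cells along these boundaries. Every piece still has $\gamma\ge0$. This is because $\gamma$ is the volume for a piece of a $0$-cell, and is $(2\sqrt2/3-2m_1/\pi)\operatorname{sol}\ge0$ for a sector.

The edges of cells in $P$ are bonds or diagonals of an octahedron. None is critical, and $L$ vanishes on the diagonals. By additivity of volumes and angles, the cells in $P$ contribute $\gamma(P)$ to the energy, where $\gamma(P)$ is given by formula (12) for $P$ itself.

*Removing these contributions.* At a regular vertex, the first term of $\mathcal E$ is $8m_2\sum(1-L)$, summed over its twelve bonds. Each bond thus carries the nonnegative amount $16m_2(1-L)$. Divide this among the four polyhedra at the bond in proportion to their dihedral angles. Adding the share of $P$ to $\gamma(P)$ gives
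$$\tilde\gamma(P)=\operatorname{vol}P-\frac{2m_1}\pi\sum\operatorname{sol}+\frac{8m_2}\pi\sum\operatorname{dih}.$$
All remaining terms of the energy are nonnegative. They include all terms of $\mathcal E(w)$ for $w$ within distance $D$ of $I$. Since $\Phi(Y)=\sum_V\mathcal E'$, Lemma 3.3 gives
$$\Phi(Y)-\sum_{P\in\mathcal P}\tilde\gamma(P)\ge c_\eta|I| .$$

*Scaling back.* The left side is the volume outside $\bigcup\mathcal P$ plus terms that are invariant under dilation. Passing from $Y$ to $X$ therefore changes it by $O_\eta(\beta|I|)$. For small $\beta$, the inequality holds for $X$ with $c_\eta/2$ in place of $c_\eta$.

*Linearization.* The regular tetrahedron and octahedron are infinitesimally rigid. Near them, $\tilde\gamma$ is thus a smooth function of the edge lengths. It vanishes when all lengths are $2$.

By symmetry its first partial derivatives there are all equal. Under dilation only the volume changes, which shows that they equal $\sqrt2/6$ for the tetrahedron and $\sqrt2/3$ for the octahedron. Each bond in $X_0$ lies on two tetrahedra and two octahedra of $\mathcal P$, so it contributes at least $\sqrt2d-Cd^2$, with $C$ absolute.

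Fix $\eta$ so small, and then $\beta_0$ so small, that $C|d|\le0.4$ and that every positive $d$ makes a positive contribution to each polyhedron. The other edges of $\mathcal P$ number $O(|I|)$. Each has $d\ge-2\beta$, and so contributes at least $-O(\beta)$. A further decrease of $\beta_0$ gives (3). ∎

## 4. Locking

Let $X$ be the center set of a periodic packing by $K$. Since $K\supset(1-\beta)K_0$, Proposition 3.1 applies. Write the copy centered at $x$ as $x+U_xK$, with $U_x$ orthogonal.

For a bond $xy$, put $u=u_{xy}=(y-x)/|y-x|$. Let $r_x$ and $r_y$ be the lengths of the parts of the segment $xy$ in the two copies. Then
$$s:=|x-y|-r_x-r_y\ge0 .$$
By (2), $r_x,r_y\ge1-3b$, and hence $d\ge-6b$.

### 4.1. Frames

Fix a small constant $c_1$. The constant $c_0$ will be much smaller than $c_1$. Call $x$ *seated* if all vertices within distance $3$ of it lie in $X_0$, and all bonds between them have $d\le c_1\Delta^2$.

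**Lemma 4.1.** *A seated vertex $x$ determines a unique tile $t=t(x)$ with the following property. Put $Q_x=U_x\rho_t$. The twelve bond directions at $x$ correspond bijectively to the vectors $Q_xp$, $p\in S$, and differ from them by $O(\sqrt{c_1}\,\Delta)$.*

*Proof.* For each bond at $x$ we have $r_x-1\le d+3b$. By (2), $U_x^{-1}u$ is within $O(\sqrt{c_1}\,\Delta)$ of a point of $\Sigma$, which is unique.

Two bonds that span a triangle have directions at distance $1+O(c_1\Delta^2)$. By the choice of $\Delta$, their points of $\Sigma$ lie in the same set $\rho_tS$. This adjacency relation connects all twelve bonds. Distinct bonds have well-separated directions, so they give distinct points. ∎

For a bond from a seated vertex $x$, with corresponding $p\in S$, put
$$p_{xy}=Q_xp,\qquad g_{xy}=Q_xg_{t(x)}(p),\qquad \theta_{xy}=u_{xy}-p_{xy},\qquad w_{xy}=y-x-2p_{xy}.$$
We may assume that $|\theta_{xy}|\le\Delta/8$. If both ends are seated, define
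$$q=s+|\theta_{xy}|^2+|\theta_{yx}|^2 .$$
Then $q=O(c_1\Delta^2)$. By Lemma 2.1, $(p_{xy}+bg_{xy})\cdot(r_xu-p_{xy})=0$. Equivalently,
$$r_x-1=\tfrac12r_x|\theta_{xy}|^2-b\,g_{xy}\cdot(r_xu-p_{xy}). \tag{4}$$
Since $r_xu-p_{xy}=(r_x-1)u+\theta_{xy}$, it follows that
$$|r_x-1|+|r_y-1|+|d|\le C(q+b\sqrt q),\qquad |w_{xy}|\le C\sqrt q . \tag{5}$$

Call $x$ *inner* if all vertices within distance $10$ of it are seated. Let $\bar q(x)$ be the sum of $q$ over the bonds between those vertices.

Let $x$ be inner, and let $yz$ be a bond within distance $6$ of $x$. By (5), a tetrahedron on $yz$ agrees up to $O(\sqrt{\bar q(x)})$ with a lattice tetrahedron in the frame $Q_y$. The same is true in the frame $Q_z$. The edges at a vertex of a lattice tetrahedron form a basis of $\Lambda$. Hence there is a unique $O_{yz}\in G$ with
$$|Q_y^{-1}Q_z-O_{yz}|\le C\sqrt{\bar q(x)} . \tag{6}$$
As $G$ is finite, the product of these elements around a triangle is the identity.

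### 4.2. Matching

Let the bond from $y$ to $z$ correspond to $p=(f+f')/\sqrt2$. We call it *matched* if
$$O_{yz}=1,\qquad t(z)(-f')=t(y)(f),\qquad t(z)(-f)=t(y)(f').$$
Call a vertex $x$ *perfect* if it is inner and $\bar q(x)<c_2\Delta^2b^2$, where $c_2$ is a small constant.

**Lemma 4.2.** *If $x$ is perfect, then all edges of the tetrahedra and octahedra at $x$ are matched.*

*Proof.* Let $yz$ be a bond within distance $6$ of $x$. By Lemma 2.1, the segment $yz$ leaves each of the two copies at the center of a flat disk of radius $c\Delta$ in its boundary. Let $n_y,n_z$ be the outer unit normals of these disks.

Let $n$ be the unit normal of a plane separating the copies, directed from $y$ towards $z$. The centers of the disks are at distance $s$, so
$$c\Delta\,(|n\times n_y|+|n\times n_z|)\le s .$$
Both copies contain balls of radius $1-3b$ about their centers. Therefore $n$, $n_y$ and $-n_z$ are all close to $u_{yz}$, and we conclude that $|n_y+n_z|\le Cs/\Delta$.

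Let $p,p'\in S$ correspond to the bond at $y$ and at $z$. Put $g=g_{t(y)}(p)$, $g'=g_{t(z)}(p')$ and $O=O_{yz}$. Then $Op'=-p$, and
$$n_y=Q_y(p+bg^\perp)+O(b^2),\qquad n_z=Q_z(p'+bg'^\perp)+O(b^2).$$
By (6),
$$b\,|g^\perp+Og'^\perp|\le C\bigl(\sqrt{\bar q(x)}+\bar q(x)/\Delta+b^2\bigr)<b\Delta ,$$
provided that $c_2$ and $c_0$ are small. The choice of $\Delta$ now gives $g^\perp=-Og'^\perp$.

By (G2), the two tiles carry the same pair of labels on this bond. Comparing classes modulo $4$ leaves two possibilities.

- The tile $t(z)$ has the labels $t(y)(f)$ and $t(y)(f')$ at $-f'$ and $-f$. Then $p'=-p$ and $g'=-g$, so $O$ fixes $p$ and $g^\perp$. The two tiles have different classes.
- The tile $t(z)$ has these labels at $f$ and $f'$. Then $p'=p$ and $g'=g$, so $-O$ fixes $p$ and $g^\perp$. The two tiles have the same class.

The stabilizer of $p$ in $G$ consists of the four sign changes along $f-f'$ and $f\times f'$. By (G1), $O=1$ in the first case, and the bond is matched. In the second case $O=-1$.

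Now take a triangle containing the given edge. The product of its three elements $O$ is $1$, so the second case occurs on zero or two of its sides. If it occurred on two, all three tiles would have the same class. The first case could then not occur on the third side. Thus all three sides are matched. ∎

## 5. Cancellation

**Proposition 5.1.** *There is a constant $c_K>0$ such that every periodic packing by $K$ satisfies*
$$\Phi(X)\ge c_K\,|\{x\in X: x\text{ is not perfect}\}| .$$

*Proof.* Call a bond *inner* if both of its ends are inner. Let $n_1$ be the number of vertices that are not inner. We estimate the terms of (3).

*An identity for inner bonds.* We have
$$r_xu-p_{xy}=\tfrac12w_{xy}+\tfrac12(r_x-r_y-s)\,u .$$
Substitute this in (4), at both ends of the bond, and add. The result is
$$d=s+\tfrac12r_x|\theta_{xy}|^2+\tfrac12r_y|\theta_{yx}|^2-\tfrac b2\,(g_{xy}\cdot w_{xy}+g_{yx}\cdot w_{yx})-\tfrac b2\,E, \tag{7}$$
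where
$$E=(r_x-r_y)\,(g_{xy}+g_{yx})\cdot u-s\,(g_{xy}-g_{yx})\cdot u .$$
The first three terms of (7) add up to at least $q/4$.

If an inner vertex $x$ is not perfect, then $b\le C\sqrt{\bar q(x)}/\Delta$. In that case
$$\bar q(x)+b\sqrt{\bar q(x)}\le C\bar q(x)/\Delta . \tag{8}$$

*The term $E$.* If $x$ is perfect, the bond is matched. Then (1) and (6) give $|g_{xy}+g_{yx}|\le C\sqrt{\bar q(x)}$, and (5) gives $|E|\le C\bar q(x)$. If $x$ is not perfect, we use (5) and (8). In both cases
$$|E|\le C\bar q(x)/\Delta . \tag{9}$$

*The terms $g\cdot w$.* The six octahedra at an inner vertex $x$ correspond to the six vectors $f$. Let $P$ correspond to $f=\pm e_i$, and let $(i,j,k)$ be in cyclic order.

The four neighbors of $x$ in $P$ correspond to $(f\pm e_j)/\sqrt2$ and $(f\pm e_k)/\sqrt2$. They are the ends of two diagonals of $P$. Let $o_j$ and $o_k$ be the midpoints of these diagonals. Collecting the coefficient of each $v_{t(x)(f)}$ in (1), we obtain
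$$\sum_yg_{xy}\cdot w_{xy}=\sum_{P\ni x}J(x,P),\qquad J(x,P)=2\,\bigl(Q_xv_{t(x)(f)}\bigr)\cdot(o_j-o_k).$$
The terms involving $x$ and $p_{xy}$ have dropped out, because $\mu(i,j)=-\mu(i,k)$.

In a regular octahedron the three midpoints coincide. Rigidity of the octahedron and (5) therefore give
$$|o_j-o_k|\le C\bigl(\bar q(x)+b\sqrt{\bar q(x)}\bigr).$$

Let $P$ be an octahedron whose vertices are all inner, and let $x$ be one of them. We claim that
$$\Bigl|\sum_{y\in P}J(y,P)\Bigr|\le C\bar q(x)/\Delta . \tag{10}$$
If $x$ is not perfect, this follows from (8).

If $x$ is perfect, all edges of $P$ are matched. Its six vertices then give $P$ the same label $\alpha$, and they number its diagonals in the same way. By (6), their frames differ by $O(\sqrt{\bar q(x)})$. Replacing all six frames by $Q_x$ changes the sum by $O(\bar q(x))$. The sum then becomes
$$4\,Q_xv_\alpha\cdot\bigl[(o_2-o_3)+(o_3-o_1)+(o_1-o_2)\bigr]=0 .$$
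This proves (10).

*Summation.* Sum (7) over the inner bonds, using (9) and (10). Only $O(n_1)$ bonds and octahedra lie within a bounded distance of a vertex that is not inner. Since $q=O(\Delta^2)$, they cause a total error of $O(bn_1)$. We find
$$\sum_{\text{inner}}d\ \ge\ \Bigl(\frac14-\frac{Cb}{\Delta}\Bigr)\sum_{\text{inner}}q-Cbn_1 .$$
By (5), $d^2\le C(q+b^2)\,q$. Thus, for small $c_1$ and $c_0$,
$$\sum_{\text{inner}}(\sqrt2d-Cd^2)\ \ge\ \frac15\sum_{\text{inner}}q-Cbn_1 .$$

Each of the $O(n_1)$ remaining bonds in (3) contributes at least $\max(d,0)-Cb$. A vertex that is not inner lies within a bounded distance of a point of $X\setminus X_0$, or of a bond in $X_0$ with $d>c_1\Delta^2$. Such a bond is not inner. Hence (3) gives
$$\Phi(X)\ \ge\ (c\,c_1\Delta^2-Cb)\,n_1+\frac15\sum_{\text{inner}}q . \tag{11}$$

Recall that $b=c_0\Delta^2$. The first coefficient is positive when $c_0$ is small. This last condition on $c_0$, like the earlier ones, does not depend on $\mathcal W$.

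Finally, every inner vertex that is not perfect has $\bar q\ge c_2\Delta^2b^2$, and
$$\sum_{x\text{ inner}}\bar q(x)\le C\Bigl(\sum_{\text{inner}}q+n_1\Bigr).$$
The proposition follows from (11). ∎

## 6. From Packings to Tilings

We now prove Theorem 1.3.

Take any packing by $K$, of density $\delta$. By averaging, there are arbitrarily large cubes in which its density is at least $\delta-o(1)$. Keep the copies inside such a cube and repeat them periodically. Proposition 5.1 gives $\Phi\ge0$ for this periodic packing, so $\delta\le\operatorname{vol}(K)/\sqrt{32}$. This proves part 1. Lemma 2.2 proves one direction of part 2.

Suppose that $\delta(K)=\operatorname{vol}(K)/\sqrt{32}$. Then we obtain periodic packings in which $\Phi=o(|X|)$. By Proposition 5.1, they contain vertices $x$ that are arbitrarily far from all imperfect vertices and from the boundary of the cube.

Near such a vertex $x$, let $T_py$ be the neighbor of $y$ that corresponds to $p\in S$. All bonds there are matched, so
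$$T_{-p}=T_p^{-1},\qquad T_pT_{p'}=T_{p+p'}\quad\text{whenever } p,\ p',\ p+p'\in S .$$
The set $\sqrt2S$ consists of the vectors $\pm a_i$ and $a_i-a_j$. It follows that the three maps belonging to $a_1,a_2,a_3$ commute, and that they generate all the $T_p$.

We obtain a map $\psi$ from a large ball of sites into $X$, with $\psi(0)=x$ and $\psi(z+\sqrt2p)=T_p\psi(z)$. Give the site $z$ the tile $t(\psi(z))$. Neighboring sites agree on their common holes, and the six sites around a hole are connected by bonds. We therefore have legal labelings of arbitrarily large balls. By compactness there is a legal labeling of all the holes, and hence a tiling by $\mathcal W$. This proves part 2.

For part 3, apply the same argument to a densest packing that is invariant under a translation $\tau\ne0$. Choose the maps $U_y$ invariantly under $\tau$. Near $x$, tiles and frames are then also invariant, by Lemma 4.1.

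A path of $O(1+|\tau|)$ bonds joins $x$ to $x+\tau$. Thus $x+\tau=\psi(z_0)$ for a nonzero site $z_0$ of bounded length. Translation by $\tau$ commutes with the maps $T_p$, so
$$\psi(z+z_0)=\psi(z)+\tau .$$
The labelings of large balls therefore have period $z_0$. Only finitely many values of $z_0$ can occur, so a subsequence converges to a legal labeling with a nonzero period. The proof of Theorem 1.3 is complete. ∎

**Remark 6.1.** The body in Theorem 1.1 may be taken to have a smooth boundary. Round off the edges of $K$ from inside, changing its radial function by at most $b$ and leaving it unchanged within $\Delta/4$ of $\Sigma$. Lemma 2.2 still holds, and Lemma 2.1 holds with $4b$ in place of $3b$. The remaining arguments use only these two lemmas and the inclusion $K\supset(1-\beta)K_0$.

## 7. Appendix. A Review of the Kepler Inequalities

In this appendix, $V$ is the center set of a saturated packing of unit balls.

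**(A1) The sharp form of the Kepler conjecture** [12, §1], [8]. Each $v\in V$ has a decomposition star $D(v)$ in a compact space, on which a continuous score $\sigma$ is defined. The maximum of $\sigma$ is a constant $8\,pt$. It is attained only when the vertices within distance $2.51$ of $v$ form the face-centered cubic or hexagonal-close kissing arrangement. The Voronoi cell $\Omega(v)$ satisfies
$$\operatorname{vol}\Omega(v)+a(v)=\sqrt{32}+\frac{8\,pt-\sigma(D(v))}{4\delta_{oct}},\qquad\sum_{v\in V\cap B(0,r)}a(v)\le O(r^2),$$
where $\delta_{oct}\approx0.72$.

Summing gives $|V\cap B(0,r)|\le\operatorname{vol}B(0,r)/\sqrt{32}+O(r^2)$. If the reverse inequality also holds up to $O(r^2)$, then the deficits $8\,pt-\sigma$ in $B(0,r)$ sum to $O(r^2)$. By compactness, for every $\eta>0$ all but $O(r^2)$ of these vertices then have twelve neighbors within $\eta$ of one of the two arrangements.

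**(A2) The annulus inequality** [11], [13]. Put $L(\ell)=\max\{0,(2.52-\ell)/0.52\}$. For every packing of unit balls and every center $v$,
$$\sum_{w\ne v}L(|v-w|)\le12 .$$

**(A3) Marchal cells** [15], [11, §6.3]. Up to null sets, space is partitioned canonically into cells of uniformly bounded diameter, with boundedly many meeting any unit ball. A $k$-cell, $0\le k\le4$, has $k$ vertices in $V$, and its edges are the pairs of its vertices.

- A $1$-cell is a spherical sector of radius $\sqrt2$ centered at its vertex.
- For $k\ge2$, a $k$-cell is convex and contains its vertices.
- The $4$-cells are the tetrahedra with vertices in $V$ and circumradius less than $\sqrt2$.

The solid angles of the cells at a vertex sum to $4\pi$. Their dihedral angles along any pair of vertices at distance less than $2\sqrt2$ sum to $2\pi$.

**(A4) The cell inequalities** [11, §6.4], [13]. Put
$$\operatorname{sol}_0=3\arccos\tfrac13-\pi,\qquad m_1=\frac{2\sqrt2\operatorname{sol}_0}{4\pi-20\operatorname{sol}_0},\qquad m_2=\frac{\sqrt2\,(6\operatorname{sol}_0-\pi)}{6\,(4\pi-20\operatorname{sol}_0)} .$$
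Thus $m_1\approx1.012$, $m_2\approx0.0254$ and $8m_1-96m_2=\sqrt{32}$. For a cell $A$, define
$$\gamma(A)=\operatorname{vol}A-\frac{2m_1}{\pi}\sum_{v}\operatorname{sol}(A,v)+\frac{8m_2}{\pi}\sum_{e}\operatorname{dih}(A,e)\,L(|e|), \tag{12}$$
where the sums run over its vertices and edges. This expression vanishes on the regular tetrahedron and the regular octahedron of edge $2$.

An edge is *critical* if its length lies in a certain fixed subinterval of $[2.46,2.66]$. If $A$ has no critical edge, then $\gamma(A)\ge0$. For each critical edge $e$, the cell cluster inequality states that
$$\Gamma(e):=\sum_{A\ni e}\Bigl(\frac{\gamma(A)}{n(A)}+\omega(e,A)\Bigr)\ge0 .$$
Here $n(A)$ is the number of critical edges of $A$. The corrections $\omega(e,A)$ are bounded, and their sum over the critical edges of each cell is zero.

**The energy.** Assign each cell without critical edges to a vertex at bounded distance from it. Assign each critical edge to one of its ends. If $V$ is periodic, make these assignments periodically. Define
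$$\mathcal E(v)=8m_2\Bigl(12-\sum_{w\neq v}L(|v-w|)\Bigr)+\sum_{A\mapsto v}\gamma(A)+\sum_{e\mapsto v}\Gamma(e).$$
Every term is nonnegative, by (A2) and (A4). The angle sums in (A3) give $\sum_v\mathcal E(v)=\Phi(V)$ when $V$ is periodic. In general they give
$$\sum_{v\in V\cap B(0,r)}\mathcal E(v)=\operatorname{vol}B(0,r)-\sqrt{32}\,|V\cap B(0,r)|+O(r^2),\qquad r\ge1, \tag{13}$$
with an absolute implied constant. An explicit uniform boundary estimate of this kind is given in [6].
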